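\documentclass[11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\TT}{\mathbb T}
\newcommand{\rH}{{\rm H}}
\newcommand{\qq}{\mathfrak q}
\newcommand{\LL}{\mathscr L}
\newcommand{\KK}{\mathfrak K}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
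\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Modularity of Tate--Shafarevich groups]{Modularity of Tate--Shafarevich groups of elliptic curves and Heegner points in $p$-adic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Jetchev--Stein modularity conjecture for elliptic curves: every element of the Tate--Shafarevich group of an elliptic curve over $\Q$ is visible in a quotient of some $J_0(M)$. There is no hypothesis on the rank, the reduction, the Galois image, or the order of the element. The main analytic input is that newforms of analytic rank one are Zariski dense in the $p$-adic Hecke algebra with trivial central character.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

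Let $A$ be an abelian variety over $\Q$, with Tate--Shafarevich group
\[
\Sha(A):=\ker\Bigl\{\rH^1(\Q,A)\rightarrow\prod_v\rH^1(\Q_v,A)\Bigr\}.
\]
Following Mazur \cite{Ma}, a class $c\in\rH^1(\Q,A)$ is \emph{visible} in an abelian variety $B\supset A$ if it maps to zero in $\rH^1(\Q,B)$. The corresponding torsor is then the fibre of $B\to B/A$ above a rational point.

Call $B$ \emph{$J_0$-modular} if it receives a surjective homomorphism from $J_0(M)$ for some $M$. Equivalently, $B$ is isogenous to a product of the simple abelian varieties $A_f$ attached to weight two newforms with trivial character. A class is \emph{modular} if it is visible in a $J_0$-modular abelian variety. Our subject is the following case of \cite[Conj.~7.1.1]{JS}, which we state as in \cite{Tam}.

\begin{conj}[{\bf Jetchev--Stein}]
For every elliptic curve $E/\Q$, every class in $\Sha(E)$ is modular.
\end{conj}

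In other words, every counterexample to the Hasse principle among genus one curves over $\Q$ should be accounted for by a rational point on a modular abelian variety.

The Jacobian whose level is the conductor of $E$ does not suffice in general \cite{CM,AS}, and examples of visibility at higher level are given in \cite{AS,JS}. Classes of order $2$ are modular because they split over a quadratic field, and classes of order $3$ are modular by \cite{Ma}. The closest earlier result is due to Tamiozzo \cite{Tam}. He treats classes of prime order $p$, under hypotheses on $E$ and $p$, using the non-triviality of the bipartite Euler system of Bertolini--Darmon \cite{BD}. We prove the conjecture in full.

\begin{ThmA}
Let $E/\Q$ be an elliptic curve. Then every class in $\Sha(E)$ is modular.
\end{ThmA}

In arbitrary rank, the non-triviality of systems of derived Heegner classes is known under restrictions on $p$, by way of Iwasawa main conjectures \cite{Zh,Sw,BCGS}. We use the following density statement in its place. Let $p$ be any prime and $N\geqslant1$ an integer prime to $p$. Let $\TT(N)$ be the $p$-adic Hecke algebra of the weight two forms on $\Gamma_0(Np^r)$, $r\geqslant0$ (see \S\ref{sec:symbols}).

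\begin{ThmB}
The weight two newforms of analytic rank one are Zariski dense in $\Spec\TT(N)$.
\end{ThmB}

\begin{rem}
Gluing along $E$ shows that finitely many modular classes are visible in a single $J_0$-modular abelian variety. In particular, modular classes form a group. Since visible subgroups are finite, Theorem~A implies that $\Sha(E)$ is finite if and only if it is entirely visible in one quotient of some $J_0(M)$.
\end{rem}

\begin{rem}
Jetchev and Stein also consider modular abelian varieties of higher dimension, and visibility in $J_0(M)$ itself. We do not prove those statements, and we give no bound for $M$.
\end{rem}

Here is an outline of the proofs. For Theorem~B, we evaluate the universal eigenform at Heegner points, in the manner of Bertolini--Darmon--Prasanna \cite{BDP}, Liu--Zhang--Zhang \cite{LZZ} and Loeffler \cite{Lo}. The resulting elements of $\TT(N)$ satisfy a proportionality with winding elements, of the type found by Gross--Kohnen--Zagier \cite{GKZ}. It shows that their generic nonvanishing is governed by complex $L$-values in large weight. These values do not depend on $p$. We can therefore change the prime and remove the primes in the level one at a time, a strategy borrowed from Khare--Wintenberger \cite{KW}. At the end we have $(N,p)=(1,2)$, where one specialization shows that the relevant element is a unit.

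For Theorem~A, we use that all Galois cohomology classes for a newform of analytic rank one come from rational points. By Theorem~B and Ribet's level raising argument \cite{Ri}, this produces many modular classes at a generic, non-classical deformation of $T_pE$. Choosing the deformation close to $T_pE$, we show that the only remaining obstruction lies in a group of everywhere locally trivial classes. This group vanishes for $p\geqslant5$, but not always for $p=2,3$ \cite{Cr}, and these two primes need separate arguments.

\section{Heegner points in $p$-adic families}

All newforms are cuspidal with trivial character. We fix embeddings of $\overline\Q$ into $\mathbf C$ and $\overline\Q_p$, and write $\eps$ for the $p$-adic cyclotomic character.

\subsection{Iwasawa algebras}

Let $K={\rm PGL}_2(\Z_p)$, with principal congruence subgroups $K_r$, and put
\[
\Lambda:=\Z_p[[K]][1/p],\qquad\Lambda_r:=\Z_p[[K_r]][1/p].
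\]
The ring $\Lambda_4$ is a Noetherian domain. For even $k\geqslant2$ let $W_k={\rm Sym}^{k-2}\Q_p^2\otimes\det^{1-k/2}$. Bounds of the following kind are due to Fu \cite{Fu}, building on Ardakov--Wadsley \cite{AW}. We give a direct proof valid for all $p$.

\begin{lem}\label{lem:iw}
\begin{enumerate}
\item[(i)] If $0\neq\mu\in\Lambda_4$, then $\dim\ker(\mu\vert W_k)$ is bounded independently of $k$.
\item[(ii)] If $0\neq\mu\in\Lambda$, then $\mu$ has rank $\gg k$ on $W_k$ for all large $k$.
\end{enumerate}
\end{lem}

\begin{proof}
Identify $W_k$ with the polynomials of degree at most $\kappa=k-2$. An element of $K_4$ acts by $P\mapsto(cz+d)^\kappa P(\frac{az+b}{cz+d})$, for a matrix $\sm abcd\equiv1\pmod{p^3}$. Put $\partial=p\,d/dz$. By Taylor's formula this operator is
\[
\sum_{n\geqslant0}(cz+d)^\kappa\frac{u^n}{n!}\partial^n,\qquad u=\frac1p\Bigl(\frac{az+b}{cz+d}-z\Bigr)\in p^2\Z_p\langle z\rangle.
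\]
Hence $\mu\in\Lambda_4$ acts as $\sum_nB_n(\kappa,z)\partial^n$, with $B_n\in\Q_p\langle\kappa,z\rangle$ tending to $0$. The $B_n$ are not all zero, because polynomials are dense in the continuous functions on $K_4$. Divide them by a generator of the ideal of $\Q_p\langle\kappa\rangle$ generated by their coefficients. This affects the kernel for only finitely many $k$, and ensures that for each $\kappa\in\Z_p$ some $B_n(\kappa,\cdot)$ is nonzero. The largest index $n_0(\kappa)$ for which the Gauss norm of $B_n(\kappa,\cdot)$ is maximal is then locally constant on $\Z_p$, hence bounded.

Fix $\kappa$, and choose $z_0\in\mathcal O_{\mathbf C_p}$ at which $B_{n_0}$ attains its Gauss norm. Let $P\neq0$ be in the kernel, and let $j$ be the least index for which $|(\partial^jP)(z_0)|$ is maximal. Suppose $j\geqslant n_0$. Apply $\partial^{j-n_0}$ to $\sum B_n\partial^nP=0$ and evaluate at $z_0$. Since $\partial$ strictly decreases Gauss norms, the term $B_{n_0}\partial^jP$ strictly dominates all the others in the Leibniz expansion, which is impossible. So $j<n_0$, and the kernel has dimension at most $n_0$. This proves (i).

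As $K$ has no non-trivial finite normal subgroup, $\Lambda$ is prime \cite[Thm.~F]{AB}. Thus $\Lambda\mu\Lambda$ contains a regular element, and hence a nonzero element $\sum x_i\mu y_i$ of $\Lambda_4$. Now (ii) follows from (i).
\end{proof}

\subsection{Completed modular symbols}\label{sec:symbols}

Let $\Delta_0={\rm Div}^0(\mathbf P^1(\Q))$, and consider the finitely generated right $\Lambda$-module
\[
M=M(N):=(\Delta_0\otimes\Lambda)_{\Gamma_0(N)}.
\]
For $U\subset K$ open, $M\otimes_\Lambda(\Q_p[K/U]\otimes W_k)$ is the space of weight $k$ modular symbols of tame level $\Gamma_0(N)$ and level $U$ at $p$. The operators $T_q$, $q\nmid Np$, act semisimply on it.

Let $\TT=\TT(N)$ be the inverse limit of the $\Z_p$-algebras generated by the $T_q$ on the spaces $M\otimes_\Lambda\Q_p[K/K_r]$. It is reduced and acts faithfully on $M$. Let $S$ be the set of places dividing $Np\infty$, and $G_S$ the Galois group of the maximal extension of $\Q$ unramified outside $S$. There is a continuous two-dimensional determinant \cite{Ch} of $G_S$ over $\TT$ with $\tr({\rm Frob}_q)=T_q$ and $\det=\eps$. In particular, $\TT$ is Noetherian.

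A \emph{point} $x$ of $\TT$ is a continuous homomorphism to a finite extension of $\Q_p$. We write $V_x$ for the associated representation, enlarging the coefficients when necessary. A newform of weight $k$ and level dividing $Np^\infty$ defines the point $T_q\mapsto q^{1-k/2}a_q$.

\begin{lem}\label{lem:tf}
The module $M$ embeds in a free $\Lambda$-module of finite rank.
\end{lem}

\begin{proof}
The group $\Gamma=(\Gamma_0(N)/\pm1)\cap K_4$ is free, say on $\gamma_1,\dots,\gamma_h$, and dense in $K_4$. Its dualizing module is $\Delta_0$. Hence $M'=(\Delta_0\otimes\Lambda_4)_\Gamma$ is the cokernel of $(\gamma_i-1)_i:\Lambda_4\to\Lambda_4^h$, which is the Auslander transpose of the trivial module. The kernel of the map from $M'$ to its double dual is therefore ${\rm Ext}^1_{\Lambda_4}(\Q_p,\Lambda_4)$. This vanishes because $K_4$ is a Poincar\'e duality group of dimension $3$. Finally, $M$ is a direct summand of $M'\otimes_{\Lambda_4}\Lambda$.
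\end{proof}

Let $\mathcal Q$ be the Artinian ring of fractions of $\Lambda$. Nilpotent Hecke operators on submodules of $M$ are zero, by semisimplicity at finite level. Fitting's lemma therefore gives
\[
M\otimes_\Lambda\mathcal Q=\bigoplus_\qq M_\qq,
\]
a finite sum over primes $\qq$ of $\TT$, where $M_\qq\neq0$ is killed by $\qq$ and $\TT\smallsetminus\qq$ acts invertibly on it. We call these primes \emph{generic}. Their intersection is zero, so they include the minimal primes.

\begin{prop}\label{prop:count}
Let $a\in\TT$.
\begin{enumerate}
\item[(i)] If $a$ lies in no generic prime, then for each $r$ the number of newforms of weight $k$ and level dividing $Np^r$ in $V(a)$ is bounded independently of $k$.
\end{enumerate}
Now let $\qq$ be a generic prime with $a\notin\qq$.
\begin{enumerate}
\item[(ii)] For infinitely many $k$, the set $V(\qq)\smallsetminus V(a)$ contains $\gg k$ newforms of weight $k$, level dividing $N$ and root number $+1$.
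\item[(iii)] There is an $\eta\in\TT$, lying in no generic prime, which vanishes at every point $x$ for which $V_x$ is reducible, dihedral or projectively finite.
\item[(iv)] The set $V(\qq)\smallsetminus V(a)$ contains weight two newforms of both root numbers.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $j=\max(4,r)$. The $\Lambda_j$-module $M/aM$ is torsion, hence a quotient of a finite sum $\bigoplus\Lambda_j/\mu_i\Lambda_j$ with $\mu_i\neq0$. Apply Lemma~\ref{lem:iw}(i) to $\Q_p[K/K_r]\otimes W_k$.

(ii) Choose $N'\mid N$ minimal such that $M(N')_\qq\neq0$. The degeneracy maps to lower tame level kill $M(N')_\qq$. Let $M^\flat$ be a nonzero eigenspace of the Atkin--Lehner involution $w_{N'}$ on $a(M(N')\cap M(N')_\qq)$, with sign $w$. For any coefficient module $W$ as above, the eigensystems in the image of $M^\flat\otimes_\Lambda W$ in $M(N')\otimes_\Lambda W$ lie in $V(\qq)\smallsetminus V(a)$. The cuspidal ones have tame conductor $N'$ and root number $(-1)^{k/2}ww_p$, where $w_p$ is the local root number at $p$.

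By Lemma~\ref{lem:tf}, some homomorphism $M(N')\to\Lambda$ takes a nonzero value $\mu$ on $M^\flat$. The dimension of the above image is at least the rank of $\mu$ on $W$. Take $W=W_k$ with $(-1)^{k/2}=w$. The Eisenstein part and the multiplicities are bounded, so (ii) follows from Lemma~\ref{lem:iw}(ii).

(iii) The elements $\tr([g^{60},h^{60}])-2$, for $g,h\in G_S$, vanish at the points in question. They do not all vanish at a non-CM newform. There are boundedly many CM newforms of level dividing $N$ in each weight. By (ii), the ideal generated by these elements is thus contained in no generic prime, and prime avoidance gives $\eta$.

(iv) Replace $a$ by $a\eta$, so that no Eisenstein series occur. Let $C_{\rm ns}\subset K$ be the unramified non-split torus. Its normalizer acts on $K/C_{\rm ns}$ through an involution. The $\pm$-part of $\Z_p[[K/C_{\rm ns}]][1/p]$ surjects onto $W_k$ whenever $(-1)^{k/2-1}=\pm1$, so it is not killed by $\mu$. Hence, for either sign, $\mu$ is nonzero on $W=\Q_p[K/K_rC_{\rm ns}]^\pm$ for large $r$. By \cite[Thm.~4]{Pr}, the involution acts on a $C_{\rm ns}$-fixed vector of a generic irreducible representation of ${\rm PGL}_2(\Q_p)$ by the local root number. So both values of $w_p$ occur.
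\end{proof}

\subsection{Logarithms of Heegner points}

We shall use the following consequence of the $p$-adic analytic subgroup theorem \cite{FP}.
\begin{equation}\label{eq:log}
\parbox{0.85\textwidth}{If $B/\Q$ is a simple abelian variety, $P\in B(\Q)$ has infinite order, and $\omega\neq0$ is an invariant differential over $\overline\Q$, then $\log_\omega P\neq0$ in $\overline\Q_p$.}
\end{equation}
Indeed, otherwise $P$ lies in an algebraic subgroup on whose Lie algebra $\omega$ vanishes, whereas $\Z P$ is Zariski dense.

Call a fundamental discriminant (possibly $1$) \emph{admissible} if it is the square of a unit in $\Z_v$ for every prime $v\mid2Np$. Let $D>0>d$ be coprime and admissible. Let $\chi$ be the corresponding genus character of $\Q(\sqrt{Dd})$. Every $v\mid Np$ splits in this field, and $\chi$ is trivial on the primes above $v$. Choosing one prime above each such $v$ determines Heegner points $x_{\mathfrak a}$, indexed by ideal classes, on all the curves $X_0(m)$ with $m\mid(Np)^\infty$. We choose the prime above $p$ so that the level structure at $p$ is the canonical subgroup. Put
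\[
y_{D,d}:=\sum_{\mathfrak a}\chi(\mathfrak a)([x_{\mathfrak a}]-[\infty]).
\]
For a weight two newform $f$ of level dividing $Np^\infty$, let $y^f_{D,d}$ be the $f$-component of this divisor at the level of $f$. The Gross--Zagier formula \cite[Thm.~I.6.3]{GZ} reads
\begin{equation}\label{eq:GZ}
\hat h(y^f_{D,d})=c_f\sqrt{|Dd|}\;\frac{d}{ds}\bigl(L(f\otimes\chi_D,s)L(f\otimes\chi_d,s)\bigr)\Big\vert_{s=1},
\end{equation}
with $c_f\neq0$ independent of $D$ and $d$. By \cite{KL}, if a weight two newform $g$ has analytic rank $r\leqslant1$, then $A_g(\Q)$ has rank $r\dim A_g$ and $\Sha(A_g)$ is finite.

\begin{prop}\label{prop:bdp}
There is an element $\LL_{D,d}\in\TT$ such that, for every weight two newform $f$,
\[
\LL_{D,d}(f)=\prod_{v\mid Np}L_v(f,1)^{-1}\cdot\log_{\omega_f}(y_{D,d}).
\]
This value is nonzero if and only if \eqref{eq:GZ} is nonzero. If $(N,p)=(1,2)$, then $\LL_{1,-7}$ is a unit.
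\end{prop}

\begin{proof}
Let $\varphi:\TT\to\Z_p$ be a linear form factoring through a finite level. Then $\sum_{(n,Np)=1}\varphi(T_n)q^n$ is a weight two form on some $\Gamma_0(N^3p^r)$. Its primitive
\[
G_\varphi=\sum_{(n,Np)=1}n^{-1}\varphi(T_n)q^n
\]
is a $p$-adic modular form of weight zero over $\Z_p$, that is, an integral function on the ordinary locus of $X_0(N^3)$. The sum $\sum\chi(\mathfrak a)G_\varphi(x_{\mathfrak a})$ is integral, unramified and fixed by Frobenius, so it lies in $\Z_p$. It is linear in $\varphi$, and therefore equals $\varphi(\LL_{D,d})$ for a unique $\LL_{D,d}\in\TT$.

Let $g=\sum_{(n,Np)=1}a_n(f)q^n$, with primitive $G$ as above, and put $F(x)=\log_{\omega_g}([x]-[\infty])$. Abelian integrals are analytic on open discs \cite[\S3]{KRZ}, so $F-G$ is constant on each ordinary residue disc with canonical level structure. Since $U_pg=0$, both $F$ and $G$ sum to zero over the $p$ points of any divisor $U_p(x)$. These points lie in a single residue disc, and every disc arises in this way. Hence $F=G$. Now write $g$ as a combination of the forms $f(mz)$. The degeneracy maps permute the $x_{\mathfrak a}$ by classes in $\ker\chi$, and the formula follows.

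If $y^f_{D,d}\neq0$, one of $f\otimes\chi_D$ and $f\otimes\chi_d$ has analytic rank zero. So $y^f_{D,d}$ comes from a rational point of infinite order on the other twist of $A_f$, and \eqref{eq:log} applies.

Let $(N,p)=(1,2)$. By Tate \cite{Tate}, two-dimensional semisimple mod $2$ representations unramified outside $2$ are trivial. So $\TT$ is local, and $T_n\equiv\sigma_1(n)$ modulo its maximal ideal. If $\varphi$ lifts $\TT\to\F_2$, then
\[
G_\varphi\equiv\sum_{m\ {\rm odd}}q^{m^2}\equiv1/j\pmod 2,
\]
the sum being over positive odd $m$. The only Heegner point has $j=-3375$, which is odd.
\end{proof}

\begin{prop}\label{prop:swap}
Let $f$ be a newform of weight $k$ and level dividing $Np^\infty$, with $\eta(f)\neq0$. Let $D,D'>0>d$ be admissible, with $d$ prime to $DD'$. Then
\[
\LL_{D,d}(f)\cdot L(f\otimes\chi_{D'},k/2)\neq0\quad\Longleftrightarrow\quad\LL_{D',d}(f)\cdot L(f\otimes\chi_D,k/2)\neq0.
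\]
\end{prop}

\begin{proof}
Let $C_{\rm s}\subset K$ be the diagonal torus, and consider
\[
e_D:=\sum_{b\bmod D}\chi_D(b)\{\infty,b/D\}\otimes\sm1{b/D}01\in M\otimes_\Lambda\Z_p[[K/C_{\rm s}]][1/p].
\]
Conjugation by $\sm{p^r}001$ identifies level $K_rC_{\rm s}$ with $\Gamma_0(Np^{2r})$. As $\chi_D(p)=1$, the image of $e_D$ at this level is the usual twisted winding element. We claim that
\begin{equation}\label{eq:prop}
\eta\,\LL_{D,d}^2\,e_{D'}=\eta\,\LL_{D',d}^2\,e_D.
\end{equation}
The torsion in the integral modular symbols at finite level has bounded exponent. So it suffices to check \eqref{eq:prop} on each weight two eigenspace. The Eisenstein ones are killed by $\eta$.

Let $g$ be a weight two newform. Since $\chi_D$ is even and trivial on the divisors of $Np^{2r}$, the $g$-component of $e_D$ is $\sqrt D\,L(g\otimes\chi_D,1)$ times a vector independent of $D$. This is zero if $g$ has root number $-1$, so assume that the root number is $+1$. If $L'(g\otimes\chi_d,1)=0$, then all the $y^g_{D,d}$ vanish. Otherwise they lie on one line by \cite{KL}, say $y^g_{D,d}=\lambda_Dy$ with $\lambda_D$ real algebraic. By \eqref{eq:GZ}, $\lambda_D^2$ is proportional to $\sqrt D\,L(g\otimes\chi_D,1)$. By Proposition~\ref{prop:bdp}, $\LL_{D,d}(g)$ is proportional to $\lambda_D$. This proves \eqref{eq:prop}.

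The $C_{\rm s}$-fixed vector $[1]\otimes(XY)^{k/2-1}$ defines a map $\Z_p[[K/C_{\rm s}]]\to\Q_p[K/K_rC_{\rm s}]\otimes W_k$. It carries $e_D$ to the central twisted winding element of weight $k$. The modular symbol of $f$ of the appropriate sign takes this element to a nonzero multiple of $L(f\otimes\chi_D,k/2)$. Applying it to \eqref{eq:prop} gives the result.
\end{proof}

\subsection{Nonvanishing}

\begin{thm}\label{thm:nv}
The following hold for all $m\geqslant1$, all primes $p$, and all $N$ prime to $p$.
\begin{enumerate}
\item[${\rm (L}_m)$] The number of newforms of weight $k$, level dividing $m$ and root number $+1$ with $L(f,k/2)=0$ is bounded independently of $k$.
\item[${\rm (H}_{N,p})$] No generic prime of $\TT(N)$ contains all the elements $\LL_{1,d}$.
\end{enumerate}
\end{thm}

\begin{proof}
We use \cite[Thm.~B]{FH}: among the quadratic twists of a newform with prescribed behaviour at a finite set of places containing the bad and infinite ones, infinitely many have nonzero central value if their root number is $+1$, and nonzero central derivative if it is $-1$.

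We first show that ${\rm (H}_{N,p})$ implies ${\rm (L}_{Np^r})$ for all $r$. By prime avoidance, the ideal generated by the $\eta\LL_{1,d}$ contains an element $a$ lying in no generic prime. Let $f$ have root number $+1$ and $a(f)\neq0$. Choose $d$ with $(\eta\LL_{1,d})(f)\neq0$, and then an admissible $D'>0$ prime to $d$ with $L(f\otimes\chi_{D'},k/2)\neq0$. Proposition~\ref{prop:swap} gives $L(f,k/2)\neq0$, and we conclude by Proposition~\ref{prop:count}(i).

Next we show that ${\rm (L}_N)$ implies ${\rm (H}_{N,p})$. Let $\qq$ be generic. By Proposition~\ref{prop:count}(iv), $V(\qq)$ contains a weight two newform $g$ with root number $+1$. Choose coprime admissible $D>0>d$ with $L(g\otimes\chi_D,1)L'(g\otimes\chi_d,1)\neq0$. Then $\LL_{D,d}(g)\neq0$, so $\eta\LL_{D,d}\notin\qq$. By Proposition~\ref{prop:count}(ii) and ${\rm (L}_N)$, some newform $f\in V(\qq)$ has $(\eta\LL_{D,d})(f)\neq0$ and $L(f,k/2)\neq0$. Proposition~\ref{prop:swap} gives $\LL_{1,d}(f)\neq0$, so $\LL_{1,d}\notin\qq$.

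Now ${\rm (H}_{1,2})$ holds by Proposition~\ref{prop:bdp}, and hence so does ${\rm (L}_1)$. The two implications give the theorem by induction on the number of prime factors of the level.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $0\neq a\in\TT$. Choose a generic prime $\qq$ not containing $a$, and $d$ with $\LL_{1,d}\notin\qq$. By Proposition~\ref{prop:count}(iv), there is a weight two newform $f$ with root number $-1$ and $(a\LL_{1,d})(f)\neq0$. It has analytic rank one by Proposition~\ref{prop:bdp} and \eqref{eq:GZ}.
\end{proof}

\section{Galois cohomology}

A \emph{rank one form} is a weight two newform of analytic rank one. All cocycles are continuous.

\subsection{Modular cocycles}

\begin{lem}\label{lem:kummer}
Let $f$ be a rank one form unramified outside $S$. Then $\dim\rH^1(G_S,V_f)=1$. If $B$ is isogenous to a product of varieties $A_f$ for such $f$, then $\rH^1(G_S,T_pB)=B(\Q)\otimes\Z_p$.
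\end{lem}

\begin{proof}
By \cite{KL}, the Selmer group of $V_f$ is a line spanned by a rational point. By \eqref{eq:log}, it injects into $\rH^1(\Q_p,V_f)$. The local groups $\rH^2(\Q_v,V_f)$ vanish, so $\rH^2(G_S,V_f)=0$ by Poitou--Tate duality. The Euler characteristic formula gives the first claim. It follows that $B(\Q)\otimes\Z_p$ has finite index in $\rH^1(G_S,T_pB)$. The quotient embeds in $T_p\rH^1(\Q,B)$, which is torsion-free.
\end{proof}

Let $I$ be the augmentation ideal of $\Omega=\Z_p[[G_S]]$. We identify a cocycle $z$ with the $\Omega$-linear map on $I$ sending $g-1$ to $z(g)$. For a set $\Sigma$ of rank one forms unramified outside $S$, put
\[
\KK_\Sigma:=\bigcap_{f\in\Sigma}\ \bigcap_{z\in Z^1(G_S,V_f)}\ker z\ \subset\ I.
\]
Call a cocycle \emph{modular} if it kills $\KK_\Sigma$ for the set $\Sigma$ of all such forms. This property is preserved by sums, by continuous equivariant maps of the coefficients, and by enlarging $S$. Moreover, if $z$ takes values in $T/p^k$ for a lattice $T$ and $p^tz$ is modular, then so is $z$ modulo $p^{k-t}$.

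\begin{lem}\label{lem:vis}
Let $A$ be $J_0$-modular, and let $z\in Z^1(G_S,A[p^n])$ be modular. Then the class of $z$ in $\rH^1(\Q,A)$ is modular.
\end{lem}

\begin{proof}
By compactness, the open submodule $\ker z$ contains a finite intersection of the kernels defining $\KK_\Sigma$. So $z$ factors through the image $T$ of $I$ in a finite sum of representations $V_f$. By semisimplicity, $T$ is a direct summand of $T_pB$ for some $B$ as in Lemma~\ref{lem:kummer}. That lemma shows that $[z]$ is the image of the Kummer class of a point of $B(\Q)$ under an equivariant map $\phi:B[p^n]\to A[p^n]$. The quotient of $B\times A$ by the graph of $\phi$ is $J_0$-modular and contains $A$. In its cohomology, the image of $[z]$ is minus the image of the Kummer class, which already vanishes in $\rH^1(\Q,B)$.
\end{proof}

\begin{lem}\label{lem:semi}
Consider the points $x$ of $\TT$ with $V_x$ absolutely irreducible.
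\begin{enumerate}
\item[(i)] If $x$ lies in the Zariski closure of a set $\Sigma$ of rank one forms, then the cocycles in $Z^1(G_S,V_x)$ killing $\KK_\Sigma$ form a space of dimension at least $3$.
\item[(ii)] We have $\rH^2(G_S,V_x)=0$ outside a nowhere dense closed subset of $\Spec\TT$. Whenever this vanishing holds, every element of $Z^1(G_S,V_x)$ is modular.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R$ be the Cayley--Hamilton quotient of $\TT[[G_S]]$. It is finite over $\TT$ \cite[Prop.~3.6]{WE}, and its fibre at $x$ is ${\rm End}(V_x)$ \cite[Thm.~2.22]{Ch}. For a closed submodule $\KK\subset I$, the $\TT$-module $R\hat\otimes_\Omega(I/\KK)$ is finitely generated. This follows from Nakayama's lemma, because $Z^1(G_S,U)$ is finite for finite $U$. Its fibre at $x$ has dimension $2\dim{\rm Hom}_\Omega(I/\KK,V_x)$, so the latter dimension is upper semicontinuous in $x$.

At a rank one form we have $\dim Z^1(G_S,V_f)=3$. Taking $\KK=\KK_\Sigma$ gives (i). In general $\dim Z^1(G_S,V_x)=3+\dim\rH^2(G_S,V_x)$. So the first claim in (ii) follows from Theorem~B by taking $\KK=0$, and the second follows from Theorem~B and (i).
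\end{proof}

\subsection{Level raising}

We need a theorem of Pan \cite[\S6.3, Cor.~6.3.6]{Pan}, which rests on the work of Pa\v{s}k\={u}nas--Tung \cite{PT}. It states that, for every $p$, a point of the completed Hecke algebra of a given tame level with absolutely irreducible Galois representation has a nonzero eigenspace in the completed cohomology of the modular curves of that tame level.

\begin{prop}\label{prop:raise}
Let $x$ be a point of $\TT(N)$ with $V_x$ absolutely irreducible and $\rH^2(G_S,V_x)=0$. Let $\ell\notin S$ be a prime with Frobenius $\sigma$. Assume that:
\begin{itemize}
\item $\sigma$ has eigenvalues $1$ and $\ell$ on $V_x$,
\item $(\sigma-\ell)z(\sigma)\neq0$ for some $z\in Z^1(G_S,V_x)$.
\end{itemize}
Then every element of $Z^1(G_{S\cup\{\ell\}},V_x)$ is modular.
\end{prop}

\begin{proof}
Let $\Sigma$ be the set of rank one forms in $\Spec\TT(N\ell)$ that are new at $\ell$ with $a_\ell=1$. We first show that $x$ lies in the closure of $\Sigma$.

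Let $a\in\TT(N\ell)$ vanish on $\Sigma$, and put $a'=a\cdot(\tr(\sigma)+1+\ell)$. This element vanishes at all $\ell$-new rank one forms. Ramification of $\tr$ at $\ell$ is an open condition, so by Theorem~B it vanishes at all $\ell$-new weight two newforms.

Let $H_r$ and $H_r'$ be the first homology groups, with $\Z_p$-coefficients, of the compact modular curves for ${\rm PGL}_2$ of level $K_r$ at $p$ and tame levels $\Gamma_0(N)$ and $\Gamma_0(N\ell)$. Let $\beta:H_r'\to H_r^2$ be given by the degeneracy maps, and let $\alpha$ be its Poincar\'e dual. Ihara's lemma \cite[\S4]{Ri} says that the analogue of $\beta$ at full level $Np^r$ is surjective. The connected components at full level cover ours with degree bounded independently of $r$. So some integer $e\neq0$, independent of $r$, kills the cokernel of $\beta$, and hence also the torsion in the cokernel of $\alpha$. Therefore $ea'H_r'\subset\alpha(H_r^2)$. Since $\beta\alpha=\sm{\ell+1}{T_\ell}{T_\ell}{\ell+1}$, applying $\beta$ and subtracting the two coordinates gives
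\[
e^2a'H_r\subset(T_\ell-\ell-1)H_r.
\]
By compactness the same inclusion holds for $\varprojlim H_r$.

The centre $\Z_p^\times$ acts trivially on the eigenspace of $x$ in completed cohomology, and an open subgroup of it acts freely on the components of the ${\rm GL}_2$-tower. Pan's theorem therefore provides a nonzero continuous linear form on $\varprojlim H_r$ on which $\TT(N)$ acts through $x$. It follows that $a'(x)=0$, and so $a(x)=0$. Thus $x$ lies in the closure of $\Sigma$.

For $f\in\Sigma$ we have $\rH^1(\Q_\ell,V_f)=0$, and $(\sigma-\ell)(\sigma-1)$ kills $V_f$. Hence $(\sigma-\ell)(\sigma-1)\in\KK_\Sigma$. By Lemma~\ref{lem:semi}(i), the space $Z^1(G_{S\cup\{\ell\}},V_x)$ contains a three-dimensional space of modular cocycles $z'$ with $(\sigma-\ell)z'(\sigma)=0$. The cocycle $z$ lies outside this space, and is modular by Lemma~\ref{lem:semi}(ii). Finally, the whole space has dimension at most $4$, since the value of a cocycle on a generator of tame inertia at $\ell$ lies in the line $\ker(\sigma-\ell)$.
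\end{proof}

\subsection{Deformations of elliptic curves}

Fix an elliptic curve $E/\Q$, and put
\[
T=T_pE,\qquad V=T[1/p],\qquad W=V/T.
\]
If $p$ is odd let $L=\Q$, and if $p=2$ let $L$ be an imaginary multiquadratic field. Take $N$ divisible by the prime-to-$p$ parts of the conductor of $E$ and of the square of the conductor of $L$. Then $E$ defines a point of $\TT$, and twisting by a character of $\Gal(L/\Q)$ defines an automorphism of $\TT$.

The image of Galois in ${\rm GL}(T)$ is open, or open in the normalizer of a Cartan subgroup if $E$ has CM. In both cases it contains an open group of scalars.

\begin{prop}\label{prop:disc}
The point $E$ has a neighbourhood in the rigid generic fibre of $\TT$ which is a two-dimensional polydisc over $\Q_p$, carrying a representation
\[
\rho:G_S\rightarrow{\rm GL}_2(\Z_p\langle X_1,X_2\rangle)
\]
with trace $\tr$ and with fibre $T$ at the origin. For a dense set of $x\in\Z_p^2$, the specialization $\rho_x$ has open image and $\rH^2(G_S,V_x\otimes\chi)=0$ for all characters $\chi$ of $\Gal(L/\Q)$.
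\end{prop}

\begin{proof}
The Bloch--Kato group $\rH^1_f(\Q,\ad^0V)$ vanishes. Without CM this is \cite[Thm.~B]{NT}. With CM, $\ad^0V$ is the sum of a quadratic character and a non-central critical twist of the representation of a weight three newform. The vanishing then follows from the finiteness of the class group and \cite[Thm.~14.2]{Ka}. Since $\rH^0(\Q_v,\ad^0V(1))=0$ for all finite $v$, the local quotient $\rH^1/\rH^1_f$ vanishes for $v\neq p$ and has dimension $2$ for $v=p$. So the tangent space of $\TT[1/p]$ at $E$, which embeds in $\rH^1(G_S,\ad^0V)$, has dimension at most $2$.

On the other hand, every irreducible component of $\Spec\TT$ has Krull dimension at least $3$. To see this, choose by Proposition~\ref{prop:count}(ii) a newform $f$ of level dividing $N$ that lies on the given component only. By the infinite fern of Gouv\^ea--Mazur \cite[Cor.~2.28]{Em}, a component $\mathcal Y$ through $f$ of the $p$-adic Hecke algebra of level $\Gamma_1(N)$ and all weights has dimension at least $4$. The classical points of level $N$ are dense in $\mathcal Y$ and have trivial nebentypus, so they are twists of points of $\TT$. Hence $\mathcal Y$ lies in the image of the twisting morphism from $\Spec\TT[[\Z_p^\times]]$ to the space of determinants, and this morphism is finite. It follows that a twist of $f$ by a quadratic character of $p$-power conductor lies on a component of $\Spec\TT$ of dimension at least $3$. Twisting back, so does $f$.

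Thus $E$ is a smooth $\Q_p$-point of dimension $2$, and has a polydisc as a neighbourhood. The Cayley--Hamilton algebra is Azumaya near $E$ and split at $E$, so it splits on a smaller polydisc. Shrinking once more makes $\rho$ integral. If $x\in\Z_p^2$ and $\eta(x)\neq0$, the Lie algebra of the image of $\rho_x$ is not solvable and has nonzero trace, so it is $\mathfrak{gl}_2$. The last assertion now follows from Lemma~\ref{lem:semi}(ii).
\end{proof}

We call such points $x\in\Z_p^2$ \emph{regular}, and write $T_x$ and $W_x$ for the analogues of $T$ and $W$.

\subsection{A lifting criterion}

Let $G_{L,S}\subset G_S$ be the subgroup fixing $L$. It has $p$-cohomological dimension at most $2$. Write $\Sha^i(U)$ for the subgroup of $\rH^i(G_{L,S},U)$ of classes that are locally trivial at $S$. Poitou--Tate duality pairs $\Sha^2(T)$ perfectly with $\Sha^1(W)$. Put
\[
\mathcal Z_L:=\bigl\{[z]\in\Sha^1(W)\;:\;z(g)\in(g-1)W\ \text{for all}\ g\in G_{L,S}\bigr\},
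\]
and let $\delta:\rH^1(G_{L,S},T/p^m)\to\rH^2(G_{L,S},T)$ be the connecting map. The Weil restriction $A={\rm Res}_{L/\Q}E$ is isogenous to a product of quadratic twists of $E$, so it is $J_0$-modular.

\begin{thm}\label{thm:lift}
Let $c\in\rH^1(G_{L,S},T/p^m)$. Assume that $\delta(c)$ lies in $\Sha^2(T)$ and is orthogonal to $\mathcal Z_L$. Then for every $n\geqslant m$, the class $c$ is the reduction of a class in $\rH^1(L,T/p^n)$ whose image in $\rH^1(L,E)=\rH^1(\Q,A)$ is modular.
\end{thm}

\begin{proof}
\emph{Step 1: the obstruction at $E$.} For $g\in G_{L,S}$ and $v\in T$ with $gv=\eps(g)v$, let $\cl(g,v)\in\Sha^2(T)$ be the character $[z]\mapsto\langle z(g),v\rangle$ of $\Sha^1(W)$, where $\langle\,,\rangle$ is the Weil pairing. These classes span a submodule $\mathcal C$ whose annihilator is $\mathcal Z_L$. Hence $\delta(c)\in\mathcal C$.

The classes in $\mathcal Z_L$ are inflated from $\Gal(L(W)/L)$, so they are killed by $u-1$ for any scalar $u$ in this group. Thus $\mathcal Z_L$ is finite. The local groups $\rH^2(L_v,T)$ are finite too, so $p^s\rH^2(G_{L,S},T)\subset\mathcal C$ for some $s$.

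Choose finitely many generators $\cl(g_j,v_j)$ of $\mathcal C$, with $v_j\neq0$. Let $\mathfrak g$ be the Lie algebra of the image of Galois in ${\rm GL}(V)$. We may assume that for each $j$ either $\eps(g_j)\neq1$ or $\mathfrak gv_j=V$. This is automatic without CM. With CM, $\eps(g_j)=1$ forces $g_j$ to act trivially, and we write $v_j$ as a sum of two vectors that each generate $V$ over $\mathfrak g$.

\smallskip
\emph{Step 2: moving to a regular point.} We claim that for $x\in\Z_p^2$ near $0$ there are $g_j'\in G_{L,S}$ and $v_j'\in T_x$ with $\rho_x(g_j')v_j'=\eps(g_j')v_j'$, tending to $g_j$ and $v_j$ as $x\to0$. We use the implicit function theorem, with auxiliary elements taken in pro-$p$ subgroups of $G_{L,S}$.
\begin{itemize}
\item If $\eps(g_j)\neq1$, take $\gamma$ acting on $V$ by a scalar of infinite order, and solve the equation $\det(1-\rho_x(g_j\gamma^t))=0$ for $t\in\Z_p$. Its $t$-derivative at the origin is a nonzero multiple of $1-\eps(g_j)$. The eigenvalues are distinct, so the eigenvector varies continuously.
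\item If $\mathfrak gv_j=V$, solve $(\eps^{-1}\rho_x)(g_j\gamma_1^{t_1}\gamma_2^{t_2})v_j=v_j$ for suitable $\gamma_1,\gamma_2$. This is possible because $Y\mapsto(Y-\tr Y)v_j$ maps $\mathfrak g$ onto $V$.
\end{itemize}

Fix a regular $x$ so close to $0$ that $T_x\equiv T\pmod{p^{n+s+1}}$, and that $\cl(g_j',v_j')$ and $\cl(g_j,v_j)$ agree in
\[
\rH^2(G_{L,S},T_x)/p^{s+1}=\rH^2(G_{L,S},T/p^{s+1})=\rH^2(G_{L,S},T)/p^{s+1}.
\]
By Nakayama's lemma, the span $\mathcal C_x$ of the $\cl(g_j',v_j')$ contains $p^s\rH^2(G_{L,S},T_x)$. The connecting class $\delta_x(c)$ for $T_x$ agrees with $\delta(c)$ modulo $p^{s+1}$. Hence
\begin{equation}\label{eq:cycle}
\delta_x(c)\in\mathcal C_x.
\end{equation}

This remains true if each $g_j'$ is moved slightly, keeping $\rho_x(g_j')v_j'=\eps(g_j')v_j'$. For each character $\chi$ of $\Gal(L/\Q)$, fix $z_\chi\in Z^1(G_S,T_x\otimes\chi)$ whose class is not torsion. We can arrange the following open conditions on each $g=g_j'$:
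\begin{enumerate}
\item[(a)] $\eps(g)\neq1$,
\item[(b)] $(g-\eps(g))z_\chi(g)\neq0$ for every $\chi$,
\item[(c)] the function $\det(1-\rho(g))$ on the polydisc is not identically zero.
\end{enumerate}
Condition (a) can be met because $\rho_x$ has open image. For the others we replace $g$ by $gh$, with $h$ in a small open normal subgroup $H$ of $G_{L,S}\cap\ker\rho_x$. The values $z_\chi(h)$ span $V_x$, since open subgroups of ${\rm GL}_2(\Z_p)$ have no cohomology in $V_x$. This gives (b). For (c), choose a regular point $y$ for which $V_y$ is none of the finitely many quadratic twists of $V_x$ unramified outside $S$. The Lie algebra of $\rho_y(H)$ is an ideal of $\mathfrak{sl}_2$. It is nonzero, as otherwise $\ad^0V_y\simeq\ad^0V_x$. So $\rho_y(H)$ is open in ${\rm SL}_2(\Z_p)$, and $\det(1-\rho_y(gh))\neq0$ for some $h\in H$.

\smallskip
\emph{Step 3: auxiliary primes.} Let $k$ be large. By Chebotarev's theorem, choose a set $Q$ of distinct primes $\ell_j\notin S$ whose Frobenius elements $\sigma_j\in G_{L,S}$ are sufficiently close to $g_j'$ in terms of $k$. Then $\cl(g_j',v_j')$ modulo $p^k$ annihilates every class in $\Sha^1(W_x[p^k])$ that is locally trivial at $Q$. By duality, it vanishes in $\rH^2(G_{L,S\cup Q},T_x/p^k)$. So \eqref{eq:cycle} shows that $c$ lifts to $\rH^1(G_{L,S\cup Q},T_x/p^k)$. By Shapiro's lemma, we represent the lift by a cocycle
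\[
b\in Z^1\bigl(G_{S\cup Q},(T_x/p^k)[\Gal(L/\Q)]\bigr).
\]
It suffices to show that $p^tb$ is modular for some $t$ independent of $k$. For then $b$ modulo $p^n$ is modular once $k\geqslant n+t$. It takes values in $A[p^n]$, and Lemma~\ref{lem:vis} applies.

The cocycle $[L:\Q]b$ is a sum of images of cocycles $b_\chi$ with values in $(T_x\otimes\chi)/p^k$, so we may treat each $b_\chi$ separately. Since $\chi(\sigma_j)=1$, the argument is the same for all $\chi$, and we drop $\chi$ from the notation.

\smallskip
\emph{Step 4: removing the ramification.} The group $\rH^2(G_S,T_x)$ is finite, and $\rH^3(G_S,T_x)$ is killed by $2$. So there is an $e$ such that $p^e$ kills $\rH^2(G_S,T_x)$ and all the groups $\rH^2(G_S,T_x/p^k)$.

Fix $j$, and write $\ell=\ell_j$ and $\sigma=\sigma_j$. By (c), the function $\det(1-\rho(g_j'))$ has an isolated zero at $x$ on some line. As $\sigma$ is close to $g_j'$, Weierstrass preparation shows that $\det(1-\rho(\sigma))$ has a zero $x'\equiv x\pmod{p^k}$. It is defined over the integers $\mathcal O$ of a finite extension of $\Q_p$, and $T_{x'}/p^k=(T_x/p^k)\otimes\mathcal O$.

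For large $k$, the representation $V_{x'}$ is absolutely irreducible, and $p^e$ kills $\rH^2(G_S,T_{x'})$ by Nakayama's lemma. So the reduction of $p^ez$ modulo $p^k$ lifts to a cocycle $z'\in Z^1(G_S,T_{x'})$. By (b), we have $(\sigma-\ell)z'(\sigma)\neq0$ for large $k$. Proposition~\ref{prop:raise} now shows that every element of $Z^1(G_{S\cup\{\ell\}},T_{x'})$ is modular.

Let $\iota$ be a generator of tame inertia at $\ell$. Evaluation at $\iota$ gives the localization sequence
\[
\rH^1(G_{S\cup\{\ell\}},T_{x'})\longrightarrow\ker(\sigma-\ell\mid T_{x'})\longrightarrow\rH^2(G_S,T_{x'}).
\]
Lift $b(\iota)$ to $r\in T_{x'}$. Then $(\sigma-1)r$ lies in the middle term, and it reduces to $(\ell-1)b(\iota)$ because $\sigma b(\iota)=\ell b(\iota)$. By exactness, some cocycle takes the value $p^e(\sigma-1)r$ at $\iota$. Reduce it modulo $p^k$ and apply a $\Z_p$-linear retraction $\mathcal O\to\Z_p$. We obtain a modular cocycle in $Z^1(G_{S\cup\{\ell\}},T_x/p^k)$ with value $p^e(\ell-1)b(\iota)$ at $\iota$.

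By (a), the valuations of the $\ell_j-1$ are at most a constant $e'$ independent of $k$. Hence $p^{e+e'}b$ differs by a modular cocycle from an element of $Z^1(G_S,T_x/p^k)$. After multiplication by $p^e$, that element lifts to $Z^1(G_S,T_x)$, so it becomes modular by Lemma~\ref{lem:semi}(ii). Thus $p^{2e+e'}b$ is modular, as required.
\end{proof}

\section{Main results}

To prove Theorem~A it suffices to consider a class of $p$-power order. We represent it by an element $c\in\rH^1(G_S,T/p^n)$ of the Selmer group, with $n\geqslant2$. Since $c$ lifts locally to $T$, the class $\delta(c)$ is locally trivial.

\subsection{The primes $p\neq3$}

\begin{proof}[Proof of Theorem~A for $p\geqslant5$]
Let $[z]\in\mathcal Z_\Q$. An equation $z(g)=(g-1)w$ persists in a neighbourhood of $g$. By compactness, there is a $k$ such that $z(g)\in(g-1)E[p^k]$ for all $g$. Increasing $k$, we get a class in $\rH^1(\Q,E[p^k])$ that is trivial at every place. For $p\geqslant5$ such a class is zero, by Paladino--Ranieri--Viada \cite{PRV} (see also \cite{LW,Cr}). So $\mathcal Z_\Q=0$, and Theorem~\ref{thm:lift} applies with $m=n$.
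\end{proof}

\begin{proof}[Proof of Theorem~A for $p=2$]
The group $G=\Gal(\Q(W)/\Q)$ contains a non-trivial scalar, so $\rH^1(G,W)$ has finite exponent. Choose $L$ linearly disjoint from $\Q(W)$, with degree divisible by this exponent. Every $z\in\mathcal Z_L$ is inflated from $\Gal(L(W)/L)=G$, so it is the restriction of some $z_0\in\rH^1(G,W)$. Its corestriction is $[L:\Q]z_0=0$. By the projection formula, $\delta({\rm res}_Lc)$ is orthogonal to $\mathcal Z_L$.

By Theorem~\ref{thm:lift}, the image of $c$ in $\rH^1(\Q,A)$ is modular. Since $E\to A$ is an embedding, the class of $c$ in $\rH^1(\Q,E)$ is modular too.
\end{proof}

\subsection{The prime $p=3$}

We show that the obstruction is killed by $3$, and then treat $\rH^1(\Q,E[3])$ directly.

\begin{lem}\label{lem:three}
For $p=3$ we have $3\mathcal Z_\Q=0$.
\end{lem}

\begin{proof}
Let $G\subset{\rm GL}_2(\Z_3)$ be the image of Galois, in a basis $e_1,e_2$ for which complex conjugation is $\tau={\rm diag}(1,-1)$. Let $z=(z_1,z_2)\in Z^1(G,W)$ satisfy $z(g)\in(g-1)W$ for all $g$. We must show that $3z$ is a coboundary.

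This is clear if $G$ contains one of the scalars $4$ and $-1$. If $E$ has CM, then $h\tau h\tau=\det h$ for $h$ in the Cartan subgroup, so $4\in G$. We may therefore assume that $E$ has no CM and that $-1\notin G$. Then the image of $G$ modulo $3$ does not contain $-1$, so it has order $2$ or $6$. Thus $G=P\rtimes\langle\tau\rangle$ with $P$ an open pro-$3$ group. Let $s$ and $t$ be the least valuations of the upper right and lower left entries of the elements of $P$. Some curve isogenous to $E$ has a rational cyclic isogeny of degree $3^{s+t}$. The only non-cuspidal rational point of $X_0(27)$ has CM, so $s+t\leqslant2$.

Normalize $z$ so that $z(\tau)=0$. Let $D\subset P$ be the diagonal subgroup. Then $z_2(D)=0$. By the hypothesis, $z$ vanishes on the elements of $D$ fixing $e_1$. So $z|_D$ is inflated from a group isomorphic to $\Z_3$ acting faithfully on $(\Q_3/\Z_3)e_1$. Subtracting the coboundary of a multiple of $e_1$, we may assume that $z(D)=0$.

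Call $\gamma\in P$ \emph{odd} if $\tau\gamma\tau=\gamma^{-1}$. Every element of $P$ is uniquely $\gamma d$, with $\gamma$ odd and $d\in D$, and $z(\gamma d)=z(\gamma)$. An odd element has the form $\gamma=\sm\alpha xy\alpha$, with $\alpha^2-xy=1$ and $\alpha\equiv1\pmod3$. The relation $z(\gamma^{-1})=\tau z(\gamma)$ gives
\begin{equation}\label{eq:odd}
(1+\alpha)z_1(\gamma)=xz_2(\gamma).
\end{equation}
If $y=0$, the hypothesis gives $z_2(\gamma)=0$. So $z$ vanishes on the upper triangular subgroup $B\subset P$.

Fix $d={\rm diag}(a,b)\in D$ with $ab=4$. For $\gamma$ odd, put $w=z_2(\gamma)$ and $g=\gamma^{-1}d\gamma d^{-1}$. The off-diagonal entries of $g$ are $\alpha x(a/b-1)$ and $\alpha y(b/a-1)$, and $z(g)=\gamma^{-1}(d-1)z(\gamma)$. Thus $z_2(g)\in3\Z_3w$, and \eqref{eq:odd} for the odd part of $g$ gives $z_1(g)\in9\Z_3xw$. On the other hand,
\[
z_1(g)=\Bigl(\frac{\alpha(a-1)}{1+\alpha}-(b-1)\Bigr)xw,
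\]
and the factor in brackets is congruent to $1-ab=-3$ modulo $9$. Hence $3xw=0$, and so $3z_1=0$. The values of $3z$ now generate a $G$-stable subgroup of $(\Q_3/\Z_3)e_2$, which must be killed by $3^s$. This proves the lemma if $s=0$. Assume from now on that $s\geqslant1$, so that $t\leqslant1$.

Let $H\subset P$ be an open $\tau$-stable subgroup containing $B$. Suppose that $H$ contains an odd $\gamma$ with $9\mid xy$, for which $y$ has the least valuation among the lower left entries in $H$. Cubing $\gamma$ multiplies $y$ by $3+4xy$. It follows that $n\mapsto\gamma^n[e_1]$ is, up to the factor $|y|$, an isometry from $\Z_3$ onto the disc $\{[e_1+ue_2]:u\in y\Z_3\}$. Hence $H=\gamma^{\Z_3}B$.

Choose $\theta\in\Q_3/\Z_3$ with $y\theta=z_2(\gamma)$. By \eqref{eq:odd} we have $z(\gamma)=(\gamma-1)\theta e_1$. For $h=\gamma^n\beta$ with $\beta\in B$, this gives
\[
z(h)-(h-1)\theta e_1=\kappa(h)\,he_1,\qquad\kappa(h)=(\beta_{11}^{-1}-1)\theta.
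\]
The cocycle relation reads $(\kappa(h\gamma)-\kappa(\gamma))\gamma e_1=\kappa(h)e_1$, which forces $y\kappa(h)=0$. We conclude that
\begin{equation}\label{eq:H}
y\cdot z|_H\ \text{is a coboundary},\qquad(a-1)z_2(\gamma)=0.
\end{equation}

If $s+t=2$, we can take $H=P$, and \eqref{eq:H} proves the lemma. It remains to treat $s=1$ and $t=0$. In this case $\psi=3z_2$ is a homomorphism $P\to\frac13\Z/\Z$. Take $H$ to be the kernel of reduction modulo $3$. If $9\nmid a-1$, then $\psi(\gamma)=0$ by \eqref{eq:H}. Otherwise $b/a-1$ has valuation $1$. We can then take for $\gamma$ the odd part of a commutator $g$ as above, and again $\psi(\gamma)=0$. So $\psi$ vanishes on $H$, and is a multiple of the lower left entry modulo $3$. Therefore $3z$ is the coboundary of a multiple of $e_1/3$.
\end{proof}

\begin{lem}\label{lem:cubics}
Every class in $\rH^1(\Q,E[3])$ has modular image in $\rH^1(\Q,E)$.
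\end{lem}

\begin{proof}
Put $U=E[3]$. Call $\xi\in\rH^1(\Q,U)$ \emph{isotropic} if $\xi\cup\xi=0$ in ${\rm Br}(\Q)$. Such a class is represented by a plane cubic \cite{ON}. The smooth members of the pencil spanned by this cubic and its Hessian represent the same class, for elliptic curves $E'$ with $E'[3]\simeq U$ \cite{Ma,Fi}. One of them has a rational point, so $\xi$ is a Kummer class for some $E'$. Gluing $E$ and $E'$ along $U$ shows that its image is modular. This is Mazur's argument. It remains to see that the isotropic classes generate $\rH^1(\Q,U)$.

Let $F=\Q(U)$ and $Y=\rH^1(\Gal(F/\Q),U)$. Choose a generator $u$ of the Galois module $U$, which exists since complex conjugation has distinct eigenvalues. We first prove the following statement.
\begin{itemize}
\item[$(*)$] Let $S'\supset S$ be finite, and let $y_v\in\rH^1(\Q_v,U)$, $v\in S'$, be classes with $\sum_v\langle y_v,z\rangle_v=0$ for all $z\in Y$. Then they are the localizations of a class $y$ which ramifies outside $S'$ at a single prime $\ell$, and which maps inertia at $\ell$ onto $\F_3u$.
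\end{itemize}
The map sending $z$ to $\langle z(\cdot),u\rangle$ embeds $\rH^1(G_{S'},U)/Y$ in ${\rm Hom}(G_F,\F_3)$. So there is an $h\in G_F$ with $\sum_v\langle y_v,z\rangle_v=\langle z(h),u\rangle$ for all $z\in\rH^1(G_{S'},U)$. Choose $\ell$ with Frobenius close to $h$. Then $(*)$ follows from the Poitou--Tate sequence.

By reciprocity, a class that is isotropic at all places but one is isotropic. Now let $\xi$ be any class. Applying $(*)$ with all $y_v=0$, we add to $\xi$ an isotropic class ramified at a new prime, and so assume that $\xi(G_F)=U$. Let $S'$ contain the primes where $\xi$ ramifies. Each quadratic space $\rH^1(\Q_v,U)$ is hyperbolic, because the Kummer image is Lagrangian. For $v\in S'$ we can thus choose $y_v$ such that $y_v$ and $\xi_v-y_v$ are both isotropic.

If $Y\neq0$, then $Y$ is a line, detected by restriction to a subgroup of order $3$. Since $\xi(G_F)=U$, there is a prime $v_0\notin S'$ with $\xi_{v_0}=0$ whose Frobenius has order $3$ in $\Gal(F/\Q)$. Isotropic vectors span $\rH^1(\Q_{v_0},U)$. So we can add $v_0$ to $S'$ and choose an isotropic $y_{v_0}$ for which the hypothesis of $(*)$ holds.

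In either case $(*)$ gives a class $y$ such that $y$ and $\xi-y$ are isotropic away from $\ell$. Hence both are isotropic.
\end{proof}

\begin{proof}[Proof of Theorem~A for $p=3$]
Let $\bar c$ be the reduction of $c$ modulo $3^{n-1}$. Then $\delta(\bar c)=3\delta(c)$ is orthogonal to $\mathcal Z_\Q$ by Lemma~\ref{lem:three}. By Theorem~\ref{thm:lift}, $\bar c$ is the reduction of a class $c'\in\rH^1(\Q,T/3^n)$ with modular image. The difference $c-c'$ comes from $\rH^1(\Q,E[3])$, so its image is modular by Lemma~\ref{lem:cubics}. This completes the proof of Theorem~A.
\end{proof}

\end{document}
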